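\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\textbf{Classical Solutions of Fully Nonlinear Path Dependent PDEs for Rough Volterra Processes}}
\author{Claude}
\date{Autonomous unpublished manuscript}
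\maketitle

\begin{abstract}
We prove an Evans--Krylov theorem for the path dependent PDEs that Viens and Zhang associated with Volterra SDEs. The kernel may be singular, with any Hurst index $H>0$, the control acts on both drift and diffusion, and the reward is given by a backward SDE. Suppose that the coefficients of the state equation are bounded, the diffusion is uniformly elliptic, and the data are Lipschitz continuous in the current state and in an $L^1$ norm of the path. Then the value function has one derivative in time and two derivatives along the kernel, all H\"older continuous. It obeys the functional It\^o formula and is the unique classical solution of the path dependent HJB equation. No differentiability of the data is required. The result appears to be new also in Dupire's semimartingale setting. An example shows that a bounded second Fr\'echet derivative need not exist, even for smooth data. As an application, we superhedge path dependent claims in a rough volatility model with uncertain parameters.
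\end{abstract}

\section{Introduction}

\subsection{Background and an informal account of the proof}

For a uniformly nondegenerate controlled diffusion, the theorem of Evans \cite{Evans} and Krylov \cite{Krylov82} says that the value function is a classical solution of the Bellman equation. One may then apply It\^o's formula to it, and read optimal controls and hedging strategies off its derivatives. In this paper we prove such a theorem for controlled Volterra SDEs
\begin{equation}\label{intro-X}
X_s=x+\int_0^sK(s,r)\,dM_r,\qquad dM_r=b(r,X,a_r)\,dr+\sigma(r,X,a_r)\,dW_r,
\end{equation}
where $W$ is a $d$-dimensional Brownian motion and $K$ may be as singular as $(s-r)^{H-1/2}$, for any $H>0$.

The process $X$ has no Markov property. Viens \& Zhang \cite{VZ} restored it by taking as the state at time $t$ the whole path
\[
\X^t:=x+\int_0^tK^r\,dM_r,\qquad\text{where}\quad K^r_s:=K(s,r){\bf 1}_{\{s>r\}},\quad 0\le s\le T.
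\]
This path agrees with $X$ before $t$ and with their auxiliary curve $\Theta^t$ after $t$; they denote it by $X\otimes_t\Theta^t$. They proved a functional It\^o formula for $u(t,\X^t)$, extending that of Dupire \cite{Dupire}. They also showed formally that the value function of a control problem should solve the path dependent PDE (PPDE)
\begin{equation}\label{intro-HJB}
\pa_tu+\sup_{a\in A}\Big\{\tfrac12\sigma\sigma^\top:\pa^2_{KK}u+b\cdot\pa_Ku+f\big(t,\om,u,\sigma^\top\pa_Ku,a\big)\Big\}=0,\qquad u(T,\om)=g(\om).
\end{equation}
Here $\pa_K$ is differentiation in the direction $K^t$.

Whether \eqref{intro-HJB} has a classical solution was left open. Existence is a hypothesis of the nonlinear Feynman--Kac formula \cite[Theorem 4.2]{VZ} and of the hedging results for general models in \cite[Section 5]{VZ}. For control problems it is regarded as unlikely in \cite[Section 4.3]{VZ}. There are good reasons for this doubt. The equation is posed in infinite dimensions but diffuses in only $d$ directions. These directions change with time, and they are not even bounded paths.

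Our main result, Theorem \ref{thm-main}, is that a classical solution does exist when $\sigma$ is uniformly elliptic and the data are Lipschitz continuous in a suitable sense. Every derivative appearing in \eqref{intro-HJB} exists at every H\"older continuous path and is locally H\"older continuous. The equation holds pointwise, and the functional It\^o formula holds. State dependent coefficients are allowed, and so are European, Asian and discretely monitored payoffs. We assert regularity of order two only along the kernel. Example \ref{eg-Frechet} shows that this restriction is needed: the value function may fail to belong to the Fr\'echet class used in \cite{VZ}.

The proof starts from a comparison of norms. Over a time step of length $h$,
\begin{equation}\label{intro-key}
\X^{t+h}=\X^t+K^t(M_{t+h}-M_t)+\int_t^{t+h}(K^r-K^t)\,dM_r.
\end{equation}
For the fractional kernel the last term is an unbounded path. Its $L^2$ norm is of order $h^{1/2+H}$, but its $L^1$ norm is of order $h^{1+H}$, which is $o(h)$ for every $H>0$. Suppose we knew that $u$ is Lipschitz continuous in $L^1$, with constant $\Lambda$. Then the last term could be ignored at second order. On small parabolic cylinders, the function $(h,x)\mapsto u(t+h,\om+K^tx)$ of $1+d$ real variables would be very close to a solution of a uniformly parabolic Bellman equation. Applying the Evans--Krylov estimate at every scale would give a second order expansion, and a bound of the form
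\[
|\pa^2_{KK}u|\le C_\eps+\eps\Lambda\qquad\text{for all small }\eps>0.
\]

The usual stability estimates do not provide $\Lambda$. When $\sigma$ depends on the current state, a perturbation of the path enters a stochastic integral, and one obtains Lipschitz continuity only in $L^2$. However, shifting the path by $\eta$ changes equation \eqref{intro-HJB} at time $s$ by about $|\eta_s|\,|\pa^2_{KK}u|$, and such an error accumulates linearly in time. This gives
\[
\Lambda\le C\big(1+\sup|\pa^2_{KK}u|\big).
\]
We prove weighted versions of both inequalities. Together they bound $\Lambda$ and $\pa^2_{KK}u$.

\subsection{Earlier work and rough volatility models}

In Dupire's setting, which corresponds to $K=I_d$, fully nonlinear PPDEs have mainly been studied through viscosity solutions; see Ekren, Touzi, \& Zhang \cite{ETZ} and Zhou \cite{Zhou}. Peng \& Wang \cite{PW} constructed classical solutions of semilinear equations with smooth data. Bouchard \& Tan \cite{BT} treated linear equations whose H\"older coefficients depend on the current state and on an integral of the path. The closest fully nonlinear result known to us is that of Bouchard, Loeper, \& Tan \cite{BLT}, who obtained the first vertical derivative for certain equations.

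For Volterra processes, Wang, Yong, \& Zhang \cite{WYZ} treated semilinear equations with regular kernels and smooth coefficients. Linear equations with singular kernels were solved by Bonesini, Jacquier, \& Pannier \cite{BJP} for Gaussian volatility factors, and by Gasteratos \& Pannier \cite{GP} for smooth state dependent coefficients. These works differentiate a probabilistic representation of the solution, a method which does not give continuous second derivatives after a supremum over controls is taken. We know of no earlier second order regularity theorem for \eqref{intro-HJB} with a controlled diffusion and general path dependent data, even when $K=I_d$.

Several of our tools are classical. The approximation by polynomials at geometric scales follows Safonov \cite{Safonov}, Caffarelli \cite{Caffarelli} and Wang \cite{Wang}. For $K=I_d$, the gain in \eqref{intro-key} is the fact, familiar from Kolmogorov's equation, that integrated Brownian motion has parabolic degree three. Taylor expansions of path functionals were studied by Buckdahn, Ma, \& Zhang \cite{BMZ}. Dynamic programming for backward SDEs (BSDEs) is due to Peng \cite{Peng}.

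In rough volatility models, El Euch \& Rosenbaum \cite{ER} and Viens \& Zhang \cite{VZ} hedge a claim by trading the stock and forward variance, in amounts given by derivatives of the price. Our theorem supplies these derivatives for nondegenerate models that are neither affine nor Gaussian, and for payoffs with kinks. It also allows the correlation and the volatility of volatility to be uncertain in the sense of Avellaneda, Levy, \& Par\'as \cite{ALP}, in which case the pricing equation is fully nonlinear.

Section \ref{sect-eg} contains examples that delimit the regularity one can hope for. Section \ref{sect-Ito} defines the path derivatives and proves the It\^o formula. The main theorem is stated and proved in Section \ref{sect-HJB} and applied in Section \ref{sect-fin}. Standard material is collected in the Appendix.

\section{Three examples with the fractional kernel}\label{sect-eg}

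In this section all processes are scalar, and $K(s,r)=(s-r)^{H-1/2}$ with $0<H<\frac12$.

\subsection{The linear case}

Let $X_s=\om_s+\int_t^sK(s,r)dW_r$ for $s\ge t$, and $X_s=\om_s$ for $s\le t$. Put $c:=(2H)^{-1/2}$ and $\Phi(y):=\E|y+W_1|$. The function $\Phi$ is even, and $\Phi''$ is twice the standard normal density.

\begin{eg}\label{eg-2H}
Let $u(t,\om):=\E\int_t^T|X_s|ds$. The function $\Psi(y):=\Phi(0)+\frac12\Phi''(0)y^2-\Phi(y)$ satisfies $0<\Psi(y)\le C\min(y^2,y^4)$ for $y\ne0$. Hence, for some $c_1>0$,
\[
u(0,xK^0)=\int_0^Tcs^H\Phi\Big(\frac{x}{c\sqrt s}\Big)ds=u(0,0)+c_1x^2-\int_0^Tcs^H\Psi\Big(\frac{x}{c\sqrt s}\Big)ds.
\]
Substituting $s=x^2s'$, we see that the last integral is asymptotic to a positive multiple of $|x|^{2+2H}$ as $x\to0$. So for Lipschitz data the regularity along the kernel cannot exceed $2+2H$.
\end{eg}

\begin{eg}\label{eg-sup}
Let $(t_k)_{k\ge1}$ be dense in $[0,T]$, $g(\om):=\sum_k2^{-k}|\om_{t_k}|$ and $u(t,\om):=\E g(X)$. Then $u(t,xK^t)$ is a sum of convex functions of $x$. If $t<t_k$, the $k$-th of them has second derivative $c^{-1}\Phi''(0)2^{-k}(t_k-t)^{H-1}$ at $x=0$. Thus there is no time interval on which $u$ has a bounded second derivative along the kernel. Lipschitz continuity of $g$ in the uniform norm is therefore not enough. We also see that a blow-up of order $H-1$ must be allowed before each monitoring date.
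\end{eg}

\subsection{A controlled case}

\begin{eg}\label{eg-Frechet}
Let $T=2$ and $X_s=\om_s+\int_t^sK(s,r)a_rdW_r$ for $s\ge t$, with adapted controls $1\le a_r\le2$. For $k\ge1$ put $t_k:=1-2^{-k}$ and
\[
\chi_k(s):=\sin\big(2^{k+1}\pi n_k(s-t_k)\big){\bf 1}_{[t_k,t_{k+1}]}(s).
\]
The operator $K^*\chi(r):=\int_r^1K(s,r)\chi(s)ds$ is compact on $L^2[0,1]$, so we can choose the positive integers $n_k$ such that $\|K^*\chi_k\|_{L^2[0,1]}\le8^{-k}$. Let $\chi:=\sum_k\chi_k$ and
\[
g(\om):=\sin\Big(\int_0^1\chi(s)\om_sds\Big)\cos(\om_2),\qquad u(t,\om):=\sup_a\E g(X).
\]
The functional $g$ has bounded Fr\'echet derivatives of all orders.

Start from $(t_k,\lambda\chi_k)$. Then $X_2$ does not depend on $\lambda$, and $\int_0^1\chi(s)X_sds=2^{-k-2}\lambda+\zeta$, where
\[
\zeta=\int_{t_k}^1\sum_{j\ge k}K^*\chi_j(r)\,a_r\,dW_r,\qquad \E|\zeta|\le3\cdot8^{-k}.
\]
Use the control $a\equiv1$ at $\lambda\chi_k$ and $a\equiv2$ at $-\lambda\chi_k$. The two values of $\E\cos X_2$ differ by an amount bounded below uniformly in $k$. Hence, for some $c'>0$ and all $0<\lambda\le1$,
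\[
u(t_k,\lambda\chi_k)+u(t_k,-\lambda\chi_k)-2u(t_k,0)\ge c'2^{-k}\lambda-12\cdot8^{-k}.
\]
With $\lambda=3^{-k}$, the right side divided by $\lambda^2$ tends to infinity. Each $\chi_k$ is continuous, bounded by $1$ and supported in $[t_k,T]$. It follows that $u$ is not in the class $C^{1,2}_+$ of \cite{VZ}, whose members have second Fr\'echet derivatives that are bounded on bounded sets. Theorem \ref{thm-main} nevertheless applies to this example.
\end{eg}

\section{Functional It\^o formula along the kernel}\label{sect-Ito}

From now on $X$ takes values in $\R^n$ and $M$ in $\R^d$.

\begin{assum}\label{assum-K}
The kernel $K(s,r)\in\R^{n\times d}$ is continuously differentiable on $\{0\le r<s\le T\}$. For some $H\in(0,\frac12)$ and $L>0$,
\[
|K(s,r)|\le L(s-r)^{H-\frac12},\qquad|\pa_sK(s,r)|+|\pa_rK(s,r)|\le L(s-r)^{H-\frac32}.
\]
\end{assum}

This assumption is in force throughout. It consists of upper bounds only. Thus it covers $K=I_d$, the kernels $(s-r)^{H'-1/2}$ for all $H'>0$, and matrices whose entries have different Hurst indices.

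\subsection{The path derivatives}

Fix dates $0=T_0<T_1<\dots<T_m=T$; the reader may take $m=1$. For $t\in[T_{i-1},T_i)$ let $\tau_t:=T_i-t$ be the time to the next date. Define finite measures on $[0,T]$ by
\[
\nu_0(ds):=\tau_s^{H-1}ds,\qquad\nu:=\nu_0+\delta_{T_1}+\dots+\delta_{T_m}.
\]
We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the norms of $L^1(\nu)$ and $L^2(\nu)$, and $\|\cdot\|_{L^p}$ for the norm of $L^p(\mathbb P)$. The space $\Om:=C([0,T],\R^n)$ carries the uniform norm $\|\cdot\|_\infty$. It is a dense subspace of $\overline\Om:=L^2(\nu;\R^n)$. Fix $\beta\in(0,H)$ and set
\[
[\om]:=1+\|\om\|_\infty+\sup_{s\ne s'}\frac{|\om_s-\om_{s'}|}{|s-s'|^\beta},\qquad\Om^\beta:=\{[\om]<\infty\},\qquad\Om^\beta_R:=\{[\om]\le R\}.
\]
Each $\Om^\beta_R$ is given the uniform topology, in which it is compact. Unless we say otherwise, $C$ denotes a constant that depends only on the dimensions, the dates, the exponents and the constants in our assumptions.

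\begin{lem}\label{lem-K}
We have
\begin{equation}\label{K1}
\int_t^{t+h}|K^r_s|^2dr\le Ch^{2H},\qquad\int_0^T|K^r_s-K^r_{s'}|^2dr\le C|s-s'|^{2H},\qquad\|K^t\|_2\le C\tau_t^{H-\frac12}.
\end{equation}
Moreover, for $0<h\le\tau_t/4$,
\begin{equation}\label{K2}
\int\Big(\int_t^{t+h}|K^r_s-K^t_s|^2dr\Big)^{\frac12}\nu(ds)\le C\frac{h^{1+H}}{\tau_t}.
\end{equation}
\end{lem}

\begin{proof}
The first bound is immediate. For the second, let $h=s'-s>0$. The values $r>s-h$ contribute $Ch^{2H}$ by the first bound. The others contribute at most $Ch^2\int_h^\infty v^{2H-3}dv\le Ch^{2H}$.

Write $\tau=\tau_t$. On $(t,t+\tau/2]$ the measure $\nu$ has a density bounded by $2\tau^{H-1}$. Beyond this interval $|K^t|\le C\tau^{H-1/2}$. Thus $\|K^t\|_2^2\le C\tau^{3H-1}+C\tau^{2H-1}$, which gives the third bound.

The integrand in \eqref{K2} vanishes for $s\le t$. It is at most $Ch^H+Ch^{1/2}(s-t)^{H-1/2}$ for $t<s\le t+2h$, and at most $Ch^{3/2}(s-t)^{H-3/2}$ for $s>t+2h$. So the interval $(t,t+\tau/2]$ contributes at most $C\tau^{H-1}h^{1+H}$, and the rest at most $Ch^{3/2}\tau^{H-3/2}$. Both are bounded by $Ch^{1+H}/\tau$.
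\end{proof}

In particular $K^tx\in\overline\Om$ for $x\in\R^d$. We can therefore differentiate in this direction without truncating the kernel.

\begin{defn}\label{defn-C}
Let $0<\alpha\le2H$. A continuous function $u:[0,T]\times\overline\Om\to\R$ belongs to $C^{2+\alpha}_K$ if there are constants $C,\kappa$ such that the following hold for all $\om\in\Om^\beta$.

(i) For $t\le T$ and $\eta\in\overline\Om$,
\begin{equation}\label{def1}
|u(t,\om)|\le C[\om]^\kappa,\qquad|u(t,\om+\eta)-u(t,\om)|\le C[\om]^\kappa\|\eta\|_1.
\end{equation}

(ii) For $t<T$ there are a number $\pa_tu$, a vector $\pa_Ku\in\R^d$ and a symmetric $d\times d$ matrix $\pa^2_{KK}u$, depending on $(t,\om)$, such that
\[
|\pa_tu|+\tau_t^{-1/2}|\pa_Ku|+|\pa^2_{KK}u|\le C[\om]^\kappa\tau_t^{H-1},
\]
and such that the polynomial $P_{t,\om}(h,x):=u(t,\om)+h\,\pa_tu+\pa_Ku\cdot x+\frac12\pa^2_{KK}u:xx^\top$ satisfies
\begin{equation}\label{def2}
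|u(t+h,\om+K^tx)-P_{t,\om}(h,x)|\le C[\om]^\kappa\tau_t^{H-1-\frac\alpha2}\big(\sqrt h+|x|\big)^{2+\alpha}
\end{equation}
for all $0\le h\le\tau_t/4$ and $x\in\R^d$.
\end{defn}

The expansion \eqref{def2} determines the three derivatives. The first is the right time derivative of \cite{VZ}. The other two play the roles of the expressions $\langle\pa_\om u,K^t\rangle$ and $\langle\pa^2_{\om\om}u,(K^t,K^t)\rangle$ there.

\subsection{The It\^o formula}

Let $M$ be an It\^o process on $[t,T]$, on any filtered probability space, with $M_t=0$ and with bounded drift and diffusion coefficients. For $s\in[t,T]$ define the path $I^s$ by $I^s_{s'}:=\int_t^sK^r_{s'}dM_r$. We shall also use the averaged kernel
\[
K^{t,h}:=\frac1h\int_t^{t+h}K^rdr.
\]

\begin{lem}\label{lem-I}
(i) The field $(s,s')\mapsto(M_s,I^s_{s'})$ has a version whose $\beta$-H\"older norm $N$ satisfies $\|N\|_{L^p}\le C_p$ for all $p<\infty$. Also $\E\|I^s\|_2^2\le C\int_t^s\tau_r^{2H-1}dr$.

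(ii) For $0<h\le\tau_t/4$ we have $\big\|\,\|I^{t+h}-K^tM_{t+h}\|_1\big\|_{L^p}\le C_ph^{1+H}/\tau_t$.

(iii) For $0<h\le\tau_t/4$ and $|x|\le\sqrt h$,
\[
\|K^{t,h}x\|_\infty\le Ch^H,\qquad[K^{t,h}x]\le C,\qquad\|(K^{t,h}-K^t)x\|_1\le Ch^{1+H}/\tau_t.
\]
The constants depend on $M$ only through the bound on its coefficients.
\end{lem}

\begin{proof}
For deterministic $k$, the Burkholder--Davis--Gundy inequality gives
\[
\Big\|\int k_r\,dM_r\Big\|_{L^p}\le C_p\Big(\int|k_r|^2dr\Big)^{1/2}.
\]
So (i) follows from \eqref{K1} and Kolmogorov's criterion, and (ii) from \eqref{K2} and Minkowski's inequality. For (iii), use $|h^{-1}\int_t^{t+h}k_rx\,dr|\le(\int_t^{t+h}|k_r|^2dr)^{1/2}$ together with \eqref{K1} and \eqref{K2}.
\end{proof}

\begin{thm}\label{thm-Ito}
Let $u\in C^{2+\alpha}_K$.

(i) Let $J$ be a compact subinterval of some $[T_{i-1},T_i)$ and let $R\ge1$. There are $C,\bar\rho>0$, depending also on $u,J,R$, with the following property. If $\rho\le\bar\rho$, $t,t'\in J$, $\om,\om'\in\Om^\beta_R$ and
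\[
0\le t'-t\le\rho^2,\qquad|x_0|\le\rho,\qquad\|\om'-\om-K^tx_0\|_1\le\rho^{2+\alpha},
\]
then
\begin{gather*}
|\pa_tu(t',\om')-\pa_tu(t,\om)|+|\pa^2_{KK}u(t',\om')-\pa^2_{KK}u(t,\om)|\le C\rho^\alpha,\\
|\pa_Ku(t',\om')-\pa_Ku(t,\om)-\pa^2_{KK}u(t,\om)x_0|\le C\rho^{1+\alpha}.
\end{gather*}
In particular, the three derivatives are H\"older continuous on $J\times\Om^\beta_R$.

(ii) Let $\om\in\Om^\beta$, let $M$ be as above, and put $\X^s:=\om+I^s$. Then, on $[t,T]$,
\begin{equation}\label{Ito}
du(s,\X^s)=\pa_tu(s,\X^s)\,ds+\pa_Ku(s,\X^s)\cdot dM_s+\tfrac12\pa^2_{KK}u(s,\X^s):d\langle M\rangle_s.
\end{equation}
\end{thm}

\begin{proof}
(i) Let $0\le h\le\rho^2$, $|x|\le\rho$ and $\tilde\om:=\om'+K^{t',\rho^2}x$, so that $[\tilde\om]\le R+C$. Apply \eqref{K2} on $[t',t'+\rho^2]$ and on $[t,t+2\rho^2]$, as in Lemma \ref{lem-I} (iii). It shows that both $\om'+K^{t'}x$ and $\om+K^t(x_0+x)$ lie within $C\rho^{2+\alpha}$ of $\tilde\om$ in the norm $\|\cdot\|_1$. By \eqref{def1} at $\tilde\om$, the values of $u(t'+h,\cdot)$ at these two paths differ by at most $C\rho^{2+\alpha}$. Now \eqref{def2} gives
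\[
|P_{t',\om'}(h,x)-P_{t,\om}(t'-t+h,x_0+x)|\le C\rho^{2+\alpha},\qquad0\le h\le\rho^2,\quad|x|\le\rho.
\]
The quantities to be estimated are the coefficients of $h$, $\frac12xx^\top$ and $x$ in this polynomial. The claim follows by scaling and the equivalence of norms in finite dimensions.

(ii) Take a partition $(s_j)$, with small constant step $h$, of an interval $J\subset[t,T]$ as in (i). Put $\Delta_j:=M_{s_{j+1}}-M_{s_j}$. By \eqref{def1} at the path $\X^{s_{j+1}}$ and by Lemma \ref{lem-I},
\[
\E\big|u(s_{j+1},\X^{s_{j+1}})-u(s_{j+1},\X^{s_j}+K^{s_j}\Delta_j)\big|\le Ch^{1+H}.
\]
By \eqref{def2} at the path $\X^{s_j}$,
\[
\E\big|u(s_{j+1},\X^{s_j}+K^{s_j}\Delta_j)-P_{s_j,\X^{s_j}}(h,\Delta_j)\big|\le Ch^{1+\alpha/2}.
\]
Here $C$ depends also on $u,J,\om$. The sum of these errors tends to zero with $h$. By (i), the derivatives of $u$ along $(s,\X^s)$ are continuous adapted processes on $J$. So the remaining Riemann sums converge in probability to the integrals in \eqref{Ito}. This proves \eqref{Ito} on $J$. It extends to $[t,T]$ because $s\mapsto u(s,\X^s)$ is continuous and $\tau_s^{H-1}$ and $\tau_s^{2H-1}$ are integrable.
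\end{proof}

\section{Path dependent HJB equations}\label{sect-HJB}

\subsection{The main result}

Let $A$ be a separable metric space. The coefficients $b(t,\om,a)\in\R^d$, $\sigma(t,\om,a)\in\R^{d\times d}$ and $f(t,\om,y,z,a)\in\R$ are defined for $\om\in\Om$. They are Borel measurable, and continuous in $a$. The terminal reward is $g:\Om\to\R$. We write $\mu(\psi)$ for $\int\psi\,d\mu$.

\begin{assum}\label{assum-data}
There are constants $c_0,L>0$ such that the following hold.

(i) We have $c_0I_d\le\sigma\sigma^\top\le c_0^{-1}I_d$ and $|b|+|f(t,0,0,0,a)|+|g(0)|\le L$. The function $f$ is $L$-Lipschitz in $(y,z)$.

(ii) We have $|g(\om)-g(\om')|\le L\|\om-\om'\|_1$. For $\varphi=b,\sigma,f$,
\[
|\varphi(t,\om,\cdot)-\varphi(t,\om',\cdot)|\le\mu_t(|\om-\om'|),
\]
where $(\mu_t)$ is a measurable family of positive measures such that $\mu_t$ is carried by $[0,t]$ and
\begin{equation}\label{mu}
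\mu_t([0,t])\le L,\qquad\int_0^T\mu_t(\cdot)\,\nu_0(dt)\le L\nu_0.
\end{equation}

(iii) For $\varphi=b,\sigma,f$ and $\om\in\Om^\beta$, we have $|\varphi(t,\om,\cdot)-\varphi(t',\om,\cdot)|\le L[\om]\,|t-t'|^\beta$.
\end{assum}

A typical coefficient is $\bar\varphi(t,\om_t,\int_0^t\om_sds,\cdot)$, where $\bar\varphi$ is $\beta$-H\"older in its first variable and Lipschitz in the next two. Then $\mu_t$ is a multiple of $\delta_t+{\bf 1}_{[0,t]}ds$. A typical $g$ is a Lipschitz function of $\om_{T_1},\dots,\om_{T_m}$ and of $\int_0^T\psi(\om_s)ds$, with $\psi$ Lipschitz.

On the Wiener space, let $\cA_t$ be the set of $A$-valued processes on $[t,T]$ that are progressively measurable for the filtration of $W-W_t$. For $\om\in\Om$ and $a\in\cA_t$, consider
\begin{equation}\label{FBSDE}
\begin{aligned}
X&=\om+\int_t^TK^r\,dM_r,\qquad M_s=\int_t^s\big[b(r,X,a_r)\,dr+\sigma(r,X,a_r)\,dW_r\big],\\
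Y_s&=g(X)+\int_s^Tf(r,X,Y_r,Z_r,a_r)\,dr-\int_s^TZ_r\cdot dW_r.
\end{aligned}
\end{equation}
This system has a unique solution; see the Appendix. We define $I^s$, $N$ and $\X^s=\om+I^s$ as in Section \ref{sect-Ito}. The bounds of Lemma \ref{lem-I} are uniform in $(t,\om,a)$. Since $X=\X^s$ on $[0,s]$, we have $\varphi(s,X,\cdot)=\varphi(s,\X^s,\cdot)$ for $\varphi=b,\sigma,f$. The value function is
\[
u(t,\om):=\sup_{a\in\cA_t}Y^{t,\om,a}_t.
\]
Put
\[
\cH(t,\om,y,p,\gamma,a):=\tfrac12\sigma\sigma^\top:\gamma+b\cdot p+f(t,\om,y,\sigma^\top p,a),\qquad F:=\sup_{a\in A}\cH,
\]
where $b$ and $\sigma$ are evaluated at $(t,\om,a)$. Equation \eqref{intro-HJB} then reads
\begin{equation}\label{HJB}
\pa_tu+F(t,\om,u,\pa_Ku,\pa^2_{KK}u)=0\quad\text{on }[0,T)\times\Om^\beta,\qquad u(T,\cdot)=g.
\end{equation}

\begin{thm}\label{thm-main}
Let Assumptions \ref{assum-K} and \ref{assum-data} hold. Let $0<\alpha<\min(2\beta,\bar\alpha)$, where $\bar\alpha=\bar\alpha(d,c_0)$ is the Evans--Krylov exponent of Theorem \ref{thm-EK}. Then the value function extends continuously to $[0,T]\times\overline\Om$, belongs to $C^{2+\alpha}_K$, and is the only solution of \eqref{HJB} in this class. Moreover, for $t<T$, $\om\in\Om^\beta$ and $\eta\in\overline\Om$,
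\begin{gather}
|u(t,\om+\eta)-u(t,\om)|\le C[\om]^{1/\alpha}\|\eta\|_1,\label{main1}\\
|\pa_Ku(t,\om)|\le C\tau_t^{H-\frac12},\qquad|\pa_tu(t,\om)|+|\pa^2_{KK}u(t,\om)|\le C[\om]^{1/\alpha}\tau_t^{H-1}.\label{main2}
\end{gather}
\end{thm}

If the coefficients depend on $(t,\om)$ only through $\om_t$, then $\beta<H$ is arbitrary, and every $\alpha<\min(2H,\bar\alpha)$ is allowed. Example \ref{eg-2H} shows that $2H$ cannot be replaced by a larger number. The computation in Example \ref{eg-sup} shows that the power $\tau_t^{H-1}$ is attained by $g(\om)=|\om_T|$.

We fix $\alpha$ as in the theorem for the rest of the paper.

\subsection{Technical lemmas}

\begin{lem}\label{lem-stab}
Let $(\tilde b,\tilde\sigma,\tilde f,\tilde g)$ be a second set of data satisfying Assumption \ref{assum-data} (i) and (ii), possibly with other constants. Let $(\tilde X,\tilde Y)$ be the corresponding solution of \eqref{FBSDE}, for the same $(t,\om,a)$. Put $\Delta:=\sup_{y,z,a}(|b-\tilde b|+|\sigma-\tilde\sigma|+|f-\tilde f|)$. Then
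\begin{equation}\label{stab}
|Y_t-\tilde Y_t|^2\le C\,\E\Big[|g-\tilde g|^2(\tilde X)+\int_t^T\Delta(s,\tilde X)^2\nu_0(ds)\Big],
\end{equation}
with $C$ depending only on the constants of the first set. In particular, for $\om,\eta\in\Om$,
\begin{equation}\label{L2}
|Y_t^{t,\om+\eta,a}-Y_t^{t,\om,a}|^2\le C\|\eta\|_1^2+C\int_t^T\mu_s(|\eta|)^2\nu_0(ds)\le C\|\eta\|_2^2.
\end{equation}
\end{lem}

\begin{proof}
Let $\pi(s):=\E|X_s-\tilde X_s|^2$ and $D(r):=\E\Delta(r,\tilde X)^2$. The function $\pi$ is bounded and vanishes on $[0,t]$. For $s>t$,
\[
\pi(s)\le C\int_t^s(s-r)^{2H-1}\big[\mu_r(\pi)+D(r)\big]dr.
\]
For $\lambda\ge1$ we have
\[
\int_{(r,T]}(s-r)^{2H-1}e^{-\lambda(s-r)}\nu(ds)\le C\lambda^{-H}\tau_r^{H-1}.
\]
Indeed, $\nu$ has density at most $2\tau_r^{H-1}$ on $(r,r+\tau_r/2]$, and beyond this interval the integrand is at most $C\lambda^{-H}(s-r)^{H-1}\le C\lambda^{-H}\tau_r^{H-1}$.

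Set $\pi_\lambda(s):=e^{-\lambda s}\pi(s)$. As $\mu_r$ is carried by $[0,r]$, we have $e^{-\lambda r}\mu_r(\pi)\le\mu_r(\pi_\lambda)$. By Fubini's theorem and \eqref{mu},
\[
\nu(\pi_\lambda)\le C\lambda^{-H}\Big[\nu(\pi_\lambda)+\int_t^TD\,d\nu_0\Big].
\]
For large $\lambda$ this gives $\nu(\pi)\le C\int_t^TD\,d\nu_0$. Now \eqref{stab} follows from the standard $L^2$ estimate for BSDEs \cite[Chapter 4]{Zhang} and \eqref{mu}.

To get \eqref{L2}, take $\tilde\varphi(s,\cdot):=\varphi(s,\cdot+\eta)$ and $\tilde g:=g(\cdot+\eta)$, so that $\tilde X=X^{t,\om+\eta,a}-\eta$. The last inequality in \eqref{L2} follows from Jensen's inequality and \eqref{mu}.
\end{proof}

Thus $u(t,\cdot)$ extends uniquely to a Lipschitz function on $\overline\Om$, with a constant independent of $t$. The same BSDE estimate gives $|u(t,\om)|\le C(1+\|\om\|_\infty)$ on $\Om$.

The next lemma says that an approximate solution of the equation is close to $u$.

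\begin{lem}\label{lem-ver}
Fix $t<t'\le T$ and $\om\in\Om$. Let $y,q,p,\gamma$ be Borel functions on $[t,t']\times\R^d\times\Om^\beta$. Suppose they are continuous on $([t,t']\setminus S)\times\R^d\times\Om^\beta_R$ for some finite set $S$ and every $R$. For $a\in\cA_t$, let $y_s,q_s,p_s,\gamma_s$ be their values at $(s,M_s,I^s)$. Assume that for every $a$, on $[t,t']$,
\begin{gather*}
dy_s=q_s\,ds+p_s\cdot dM_s+\tfrac12\gamma_s:d\langle M\rangle_s,\\
|y_s|\le\kappa(1+N)^\kappa,\qquad|q_s|+|p_s|^2+|\gamma_s|\le k(s)(1+N)^\kappa,
\end{gather*}
where the constant $\kappa$ and the function $k\in L^1[t,t']$ do not depend on $a$. Then
\begin{equation}\label{ver}
|u(t,\om)-y_t|\le C\sup_{a\in\cA_t}\Big\|\,|u(t',\X^{t'})-y_{t'}|+\int_t^{t'}\big|q_s+F(s,\X^s,y_s,p_s,\gamma_s)\big|ds\Big\|_{L^2},
\end{equation}
where $C$ depends only on $L$ and $T$.
\end{lem}

\begin{proof}
Let $\hat Y^a$ solve the BSDE in \eqref{FBSDE} on $[t,t']$ with terminal value $u(t',\X^{t'})$. The dynamic programming principle, proved in the Appendix, states that
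\begin{equation}\label{DPP}
u(t,\om)=\sup_{a\in\cA_t}\hat Y^a_t.
\end{equation}
Let $F_s:=F(s,\X^s,y_s,p_s,\gamma_s)$ and $\ell_s:=F_s-\cH(s,\X^s,y_s,p_s,\gamma_s,a_s)\ge0$. Then
\[
dy_s=\big[q_s+F_s-\ell_s-f(s,X,y_s,\sigma^\top p_s,a_s)\big]ds+\sigma^\top p_s\cdot dW_s.
\]
Linearizing $f$ in $(y,z)$, we obtain
\begin{equation}\label{lin}
\hat Y^a_t-y_t=\E\Big[\cE_{t'}\big(u(t',\X^{t'})-y_{t'}\big)+\int_t^{t'}\cE_s(q_s+F_s-\ell_s)\,ds\Big].
\end{equation}
Here $\cE>0$ solves a linear SDE with $\cE_t=1$ and coefficients bounded by $L$, so $\|\sup_s\cE_s\|_{L^2}\le C$. Since $\ell\ge0$, \eqref{DPP} and \eqref{lin} give the upper bound for $u(t,\om)-y_t$. For the lower bound it suffices to show that $\inf_a\|\int_t^{t'}\ell_sds\|_{L^2}=0$.

Fix $\eps,R>0$, a grid $(s_j)$ of $[t,t']$ and a dense sequence in $A$. Define $a$ recursively: on $[s_j,s_{j+1})$ it equals the first term of the sequence for which $\ell_{s_j}\le\eps$. On $\{N\le R\}$ the process $(M_s,I^s)$ stays in a fixed compact set, and has a fixed modulus of continuity. By Assumption \ref{assum-data} and the density of $\Om^\beta$ in $\Om$, the function $\cH$ is continuous in $(t,\om,y,p,\gamma)$, uniformly in $a$. So, if the grid is fine enough, $\ell_s\le2\eps$ on $\{N\le R\}$ for all $s$ outside the $\eps$-neighborhood $S_\eps$ of $S$.

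In all cases $\ell_s\le k'(s)(1+N)^{\kappa+1}$, for some $k'\in L^1$ independent of $a$. By Lemma \ref{lem-I} (i),
\[
\Big\|\int_t^{t'}\ell_sds\Big\|_{L^2}\le2\eps T+C_\kappa\int_{S_\eps}k'(s)\,ds+\frac{C_\kappa}R\int_t^{t'}k'(s)\,ds.
\]
The right side can be made arbitrarily small.
\end{proof}

Apply the lemma with the constant $y=u(t',\om)$ and $q=0$, $p=0$, $\gamma=0$. By \eqref{L2} and Lemma \ref{lem-I} (i),
\begin{equation}\label{time}
|u(t,\om)-u(t',\om)|\le C\Big(\int_t^{t'}\tau_r^{2H-1}dr\Big)^{\frac12}+C(1+\|\om\|_\infty)(t'-t),\qquad\om\in\Om.
\end{equation}
Together with \eqref{L2}, this shows that $u$ is continuous on $[0,T]\times\overline\Om$.

The last lemma is finite dimensional. Let $\mathcal G$ be the class of convex functions $G$ on symmetric $d\times d$ matrices such that $G(0)=0$ and
\[
\frac{c_0}2\tr B\le G(\gamma+B)-G(\gamma)\le\frac1{2c_0}\tr B\qquad\text{for all }\gamma\text{ and all }B\ge0.
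\]
For $R\ge2$ put $k_R(s):=\min\{(1-s)^{-1},R(1-s)^{-1/2}\}$. Then $k_R\ge1$ on $[0,1)$ and
\begin{equation}\label{log}
\int_0^1k_R(s)ds=2+2\log R.
\end{equation}

\begin{lem}\label{lem-Cauchy}
Let $G\in\mathcal G$ and $R\ge2$. Let $\psi$ be locally Lipschitz on $\R^d$, with $|\psi(x)|\le(1+|x|)^3$ and $|\pa_x\psi(x)|\le R(1+|x|)$. There is $v\in C([0,1]\times\R^d)\cap C^{1,2}([0,1)\times\R^d)$ such that
\[
\pa_sv+G(\pa^2_{xx}v)=0,\qquad v(1,\cdot)=\psi,
\]
and
\[
|v|\le C(1+|x|)^3,\qquad|\pa_sv|+(1-s)^{-\frac12}|\pa_xv|+|\pa^2_{xx}v|\le Ck_R(s)(1+|x|)^3.
\]
Moreover, for $0\le s\le\frac12$ and $|x|\le1$,
\[
\big|v(s,x)-v(0,0)-s\,\pa_sv(0,0)-\pa_xv(0,0)\cdot x-\tfrac12\pa^2_{xx}v(0,0):xx^\top\big|\le C(\sqrt s+|x|)^{2+\bar\alpha}.
\]
The constant $C$ depends only on $d$ and $c_0$.
\end{lem}

This is deduced from the Evans--Krylov theorem in the Appendix. Note that $k_R(0)=1$, so the derivatives of $v$ at the origin are bounded independently of $R$.

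\subsection{From an $L^1$ bound to second derivatives}

Let $\Lambda\in[0,\infty]$ be the smallest constant such that
\begin{equation}\label{Lambda}
|u(t,\om+\eta)-u(t,\om)|\le\Lambda[\om]^{1/\alpha}\|\eta\|_1\qquad\text{for all }t\le T,\ \om\in\Om^\beta,\ \eta\in\Om.
\end{equation}
By density, \eqref{Lambda} then holds for all $\eta\in\overline\Om$. It is important that only one of the two paths has to be H\"older continuous.

\begin{prop}\label{prop-reg}
Assume $\Lambda<\infty$. Then $u\in C^{2+\alpha}_K$, $u$ solves \eqref{HJB}, and $|\pa_Ku|\le C\tau_t^{H-1/2}$. Moreover, for all $0<\eps\le\eps_0$,
\begin{equation}\label{Gamma}
|\pa_tu(t,\om)|+|\pa^2_{KK}u(t,\om)|\le C\big(\eps^{-1}+\eps^{2H}\Lambda\big)[\om]^{1/\alpha}\tau_t^{H-1}.
\end{equation}
The constants $C$ and $\eps_0>0$ depend neither on $\Lambda$ nor on $\eps$.
\end{prop}

\begin{proof}
Fix $t<T$ and $\om\in\Om^\beta$, and write $\tau:=\tau_t$, $w:=[\om]^{1/\alpha}$. We proceed in four steps.

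\medskip
\textit{Step 1. Normalization.} For $0\le s\le\frac14$ and $x\in\R^d$, define
\begin{align*}
U(s,x)&:=\tau^{-H}\big[u(t+\tau s,\om+\sqrt\tau K^tx)-u(t,\om)\big],\\
\hat F(p,\gamma)&:=\tau^{1-H}F\big(t,\om,u(t,\om),\tau^{H-\frac12}p,\tau^{H-1}\gamma\big).
\end{align*}
By \eqref{L2}, \eqref{K1} and \eqref{time},
\begin{equation}\label{U}
|U(s,x)-U(s,x')|\le C|x-x'|,\qquad|U(s,0)|\le C\sqrt s+C[\om]s.
\end{equation}
The function $\hat F$ is $C$-Lipschitz and $|\hat F(0,0)|\le C[\om]$. It is convex in $\gamma$ and satisfies the ellipticity bounds in the definition of $\mathcal G$.

We call a polynomial $P(s,x)=qs+p\cdot x+\frac12\gamma:xx^\top$ \emph{compatible} if $q+\hat F(p,\gamma)=0$. For $0<\rho\le\frac12$ and $E>0$, we say that $P$ is a \emph{$(\rho,E)$-approximation} if it is compatible and
\begin{equation}\label{approx}
|U-P|(s,x)\le E\rho^2\big(1+|x|/\rho\big)^3\qquad\text{on }[0,\rho^2]\times\R^d.
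\end{equation}

\medskip
\textit{Step 2. Comparison with a frozen equation.} Let $P$ be a $(\rho,E)$-approximation, and put $B:=1+|p|+|\gamma|+E$. Define
\[
\psi(x):=\frac{(U-P)(\rho^2,\rho x)}{E\rho^2},\qquad G(\gamma'):=\frac{\hat F(p,\gamma+E\gamma')-\hat F(p,\gamma)}E.
\]
By \eqref{U} and \eqref{approx}, Lemma \ref{lem-Cauchy} applies with $R:=C_0B/(E\rho)$, for a constant $C_0\ge1$. Let $v$ be the solution it provides, and set
\[
\phi(s,x):=P(s,x)+E\rho^2v(s/\rho^2,x/\rho).
\]
Then $\pa_s\phi+\hat F(p,\pa^2_{xx}\phi)=0$ and $\phi(\rho^2,\cdot)=U(\rho^2,\cdot)$. Write $\Xi(s,x):=k_R(s/\rho^2)(1+|x|/\rho)^3$. Since $|q|\le C[\om]B$, Lemma \ref{lem-Cauchy} yields
\begin{equation}\label{phi}
|\phi|+|\pa_x\phi-p|\le C[\om]B\rho\,\Xi,\qquad1+|\pa_x\phi|+|\pa^2_{xx}\phi|\le CB\,\Xi.
\end{equation}
We claim that, for $0\le s<\rho^2$ and $|x|\le\rho$,
\begin{equation}\label{claim}
|U-\phi|(s,x)\le C\rho^2D,\qquad\text{where}\quad D:=\Lambda w\rho^{2H}+[\om]\rho^{2\beta}B\log R.
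\end{equation}

Fix such a point $(s,x)$, and put $h:=\tau\rho^2\le\tau/4$. The path $\om+\sqrt\tau K^tx$ need not be continuous, so we replace it by $\tilde\om:=\om+\sqrt\tau K^{t,h}x$. By Lemma \ref{lem-I} (iii), $[\tilde\om]\le C[\om]$ and $\|\tilde\om-\om\|_\infty\le C\rho^{2H}$. Since $h^{1+H}/\tau=\tau^H\rho^{2+2H}$, the same lemma and \eqref{Lambda} at $\tilde\om$ give
\begin{equation}\label{err1}
\big|u(t+\tau s,\tilde\om)-u(t,\om)-\tau^HU(s,x)\big|\le C\Lambda w\tau^H\rho^{2+2H}.
\end{equation}

Start the system \eqref{FBSDE} from $(t+\tau s,\tilde\om)$, with an arbitrary control. For $r=t+\tau s'$ with $s\le s'\le\rho^2$, set
\[
\xi_{s'}:=x+\tau^{-1/2}M_r,\qquad y_r:=u(t,\om)+\tau^H\phi(s',\xi_{s'}).
\]
All moments of $\sup_{s'}|\xi_{s'}|/\rho$ are bounded by constants. By the ordinary It\^o formula and the bounds of Lemma \ref{lem-Cauchy}, Lemma \ref{lem-ver} applies on $[t+\tau s,t+h]$, with
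\[
(q_r,p_r,\gamma_r)=\big(\tau^{H-1}\pa_s\phi,\ \tau^{H-\frac12}\pa_x\phi,\ \tau^{H-1}\pa^2_{xx}\phi\big)(s',\xi_{s'}).
\]
We estimate the two terms on the right side of \eqref{ver}.

At the final time, $y_{t+h}=u\big(t+h,\om+K^t(\sqrt\tau x+M_{t+h})\big)$. The path appearing here differs from $\X^{t+h}$ by
\[
\sqrt\tau(K^{t,h}-K^t)x+\big(I^{t+h}-K^tM_{t+h}\big).
\]
Extend $M$ by zero to $[t,t+\tau s]$, so that Lemma \ref{lem-I} (ii) applies to the second term. Use \eqref{Lambda} at the path $\X^{t+h}$, which satisfies $[\X^{t+h}]\le C[\om](1+N)$. H\"older's inequality gives
\begin{equation}\label{err2}
\big\|u(t+h,\X^{t+h})-y_{t+h}\big\|_{L^2}\le C\Lambda w\tau^H\rho^{2+2H}.
\end{equation}

Next, $\|\X^r-\om\|_\infty\le C(1+N)\rho^{2\beta}$. By Assumption \ref{assum-data} (ii) and (iii), the values of $b,\sigma,f$ at $(r,\X^r)$ and at $(t,\om)$ differ by at most $C([\om]+N)\rho^{2\beta}$. Use the equation for $\phi$, then \eqref{phi} and $\rho\le\rho^{2\beta}$. With all functions evaluated at $(s',\xi_{s'})$, we get
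\begin{align*}
&\tau^{1-H}\big|q_r+F(r,\X^r,y_r,p_r,\gamma_r)\big|\\
&\qquad\le C|\phi|+C|\pa_x\phi-p|+C([\om]+N)\rho^{2\beta}\big(1+|\pa_x\phi|+|\pa^2_{xx}\phi|\big)\le C([\om]+N)\rho^{2\beta}B\,\Xi.
\end{align*}
Since $dr=\tau\,ds'$, we deduce from \eqref{log} that
\begin{equation}\label{err3}
\Big\|\int_{t+\tau s}^{t+h}\big|q_r+F(r,\X^r,y_r,p_r,\gamma_r)\big|dr\Big\|_{L^2}\le C\tau^H[\om]\rho^{2+2\beta}B\log R.
\end{equation}
Now \eqref{claim} follows from \eqref{ver}, \eqref{err1}, \eqref{err2} and \eqref{err3}.

\medskip
\textit{Step 3. Passing to a smaller scale.} Keep the notation of Step 2. Let $P'$ be the compatible polynomial with
\[
p':=p+E\rho\,\pa_xv(0,0),\qquad\gamma':=\gamma+E\,\pa^2_{xx}v(0,0),\qquad q':=-\hat F(p',\gamma').
\]
We show that there is a constant $C_1$ such that
\begin{equation}\label{incr}
|p'-p|\le C_1E\rho,\qquad|\gamma'-\gamma|\le C_1E,
\end{equation}
and such that, for every $\theta\in(0,\frac12]$, $P'$ is a $(\theta\rho,E')$-approximation with
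\begin{equation}\label{Eprime}
E':=C_1\theta^{\bar\alpha}E+C_1\theta^{-2}D.
\end{equation}

The bounds \eqref{incr} follow from Lemma \ref{lem-Cauchy}, and they imply $|q'-q|\le CE$. The polynomial $P'$ differs from the Taylor polynomial of $\phi$ at the origin in two coefficients only. First, $|\phi(0,0)|\le C\rho^2D$, by \eqref{claim} and $U(0,0)=0$. Second,
\[
|q'-\pa_s\phi(0,0)|=|\hat F(p',\gamma')-\hat F(p,\gamma')|\le CE\rho\le CD.
\]
Let $0\le s\le\theta^2\rho^2$. If $|x|\le\rho$, then \eqref{claim} and the last estimate in Lemma \ref{lem-Cauchy} give
\[
|U-P'|(s,x)\le C\rho^2D+CE\rho^2\Big(\theta+\frac{|x|}\rho\Big)^{2+\bar\alpha}\le C\big(\theta^{-2}D+\theta^{\bar\alpha}E\big)(\theta\rho)^2\Big(1+\frac{|x|}{\theta\rho}\Big)^3.
\]
If $|x|>\rho$, then \eqref{approx} and \eqref{incr} give
\[
|U-P'|\le|U-P|+|P-P'|\le CE\rho^2\Big(\frac{|x|}\rho\Big)^3=C\theta E\,(\theta\rho)^2\Big(\frac{|x|}{\theta\rho}\Big)^3.
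\]
As $\theta\le\theta^{\bar\alpha}$, this proves \eqref{Eprime}.

\medskip
\textit{Step 4. Iteration.} Fix $\theta\le\frac12$ with $C_1\theta^{\bar\alpha}\le\theta^\alpha/3$. For $\eps\le\frac12$ and a constant $C_2\ge1$, put
\[
\rho_k:=\frac\eps w\,\theta^k,\qquad E_k:=C_2w\big(\eps^{-1}+\eps^{2H}\Lambda\big)\theta^{k\alpha},\qquad k\ge0.
\]
Note that $E_0\ge C_2/\rho_0$ and $[\om]\rho_0\le1$. Let $P_0(s,x):=-\hat F(0,0)s$. By \eqref{U}, $|U-P_0|\le C(\rho_0+|x|)$ for $s\le\rho_0^2$. So $P_0$ is a $(\rho_0,E_0)$-approximation if $C_2$ is large. We fix such a $C_2$ with, in addition, $C_2\ge3C_1\theta^{-2-\alpha}$.

Suppose that Step 3 has produced $(\rho_j,E_j)$-approximations $P_j$ for $j\le k$. By \eqref{incr}, $|p_k|\le CE_0\rho_0$ and $|\gamma_k|\le CE_0$, with $C$ independent of $k$. The quantities of Step 2 therefore satisfy
\[
B_k\le CE_0,\qquad R_k\le C\theta^{-k\alpha}\rho_k^{-1}\le C\rho_k^{-2}.
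\]
Since $\alpha<2\beta$, it follows that $\rho_k^{2\beta}\log R_k\le C\rho_k^\alpha$. Also $[\om]\rho_k^\alpha=\eps^\alpha\theta^{k\alpha}$ and $\rho_k^{2H}\le\eps^{2H}\theta^{k\alpha}$. Hence
\[
D_k\le\big(C_2^{-1}+C_3\eps^\alpha\big)E_k,
\]
with $C_3$ independent of $k$, $\eps$ and $\Lambda$. Choose $\eps_0\le\frac12$ such that $C_1\theta^{-2}C_3\eps_0^\alpha\le\theta^\alpha/3$. For $\eps\le\eps_0$, \eqref{Eprime} gives $E'\le\theta^\alpha E_k=E_{k+1}$. So the construction continues for all $k$.

By \eqref{incr}, $P_k$ converges to a compatible polynomial $P_\infty$, and
\[
|p_\infty-p_k|\le CE_k\rho_k,\qquad|q_\infty-q_k|+|\gamma_\infty-\gamma_k|\le CE_k.
\]
In particular $|q_\infty|+|\gamma_\infty|\le CE_0$. Let $\rho:=\sqrt s+|x|$. If $\rho_{k+1}<\rho\le\rho_k$, then $|U-P_\infty|(s,x)\le CE_k\rho_k^2$. If $\rho>\rho_0$, then $|U|+|P_\infty|\le CE_0\rho^2$ at $(s,x)$, by \eqref{U}. In both cases
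\[
|U-P_\infty|(s,x)\le CE_0\rho_0^{-\alpha}\big(\sqrt s+|x|\big)^{2+\alpha},\qquad0\le s\le\tfrac14,\quad x\in\R^d.
\]
In the original variables this is \eqref{def2}, with $\kappa=1+1/\alpha$ and
\[
\pa_tu=\tau^{H-1}q_\infty,\qquad\pa_Ku=\tau^{H-\frac12}p_\infty,\qquad\pa^2_{KK}u=\tau^{H-1}\gamma_\infty.
\]
The expansion shows that $P_\infty$ does not depend on $\eps$, and with \eqref{U} it shows that $|p_\infty|\le C$. Compatibility of $P_\infty$ is equation \eqref{HJB} at $(t,\om)$. Finally, the bound $|q_\infty|+|\gamma_\infty|\le CE_0$ is \eqref{Gamma}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We proceed in three steps.

\medskip
\textit{Step 1. If $\Lambda$ is finite, then $\Lambda\le C$.} Assume $\Lambda<\infty$, so that Proposition \ref{prop-reg} applies. Fix $t<T$, $\om\in\Om^\beta$ and $\eta\in\Om$. Start the system \eqref{FBSDE} from $(t,\om+\eta)$, so that $\X^s=\om+\eta+I^s$. Take
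\[
(y_s,q_s,p_s,\gamma_s):=(u,\pa_tu,\pa_Ku,\pa^2_{KK}u)(s,\om+I^s).
\]
By Theorem \ref{thm-Ito}, Lemma \ref{lem-ver} applies with $t'=T$. Its terminal term is
\[
|g(\om+\eta+I^T)-g(\om+I^T)|\le L\|\eta\|_1.
\]
Equation \eqref{HJB} holds at $(s,\om+I^s)$. Hence, by Assumption \ref{assum-data} (ii) and \eqref{Gamma},
\begin{align*}
\big|q_s+F(s,\X^s,y_s,p_s,\gamma_s)\big|&\le C\mu_s(|\eta|)\big(1+|p_s|+|\gamma_s|\big)\\
&\le C\big(\eps^{-1}+\eps^{2H}\Lambda\big)[\om]^{1/\alpha}(1+N)^{1/\alpha}\mu_s(|\eta|)\,\tau_s^{H-1}.
\end{align*}
By \eqref{mu}, $\int_t^T\mu_s(|\eta|)\tau_s^{H-1}ds\le L\|\eta\|_1$. So \eqref{ver} yields
\[
\Lambda\le C\big(\eps^{-1}+\eps^{2H}\Lambda\big),\qquad0<\eps\le\eps_0.
\]
Choosing $\eps$ with $C\eps^{2H}\le\frac12$, we obtain $\Lambda\le C$.

\medskip
\textit{Step 2. $\Lambda$ is finite.} For integers $j\ge2/T_1$, define
\[
(\Pi_j\om)_s:=j\int_{(s-1/j)^+}^{s\vee(1/j)}\om_r\,dr,\qquad\varphi_j(s,\om,\cdot):=\varphi(s,\Pi_j\om,\cdot),\quad\varphi=b,\sigma,f.
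\]
We keep $g$ unchanged, and let $u_j$ be the value function for these data on the time interval $[1/j,T]$. All the preceding arguments use the coefficients only after the initial time, so they apply equally on this interval.

We check Assumption \ref{assum-data} there, with the same $c_0$ and with $L$ replaced by a constant independent of $j$. Part (i) is clear, and part (iii) holds because $[\Pi_j\om]\le[\om]$. In part (ii) take $\mu^j_s(\psi):=\mu_s(\Pi_j\psi)$. This measure has the same mass as $\mu_s$, and it is carried by $[0,s]$ when $s\ge1/j$. For $\psi\ge0$,
\[
\nu_0(\Pi_j\psi)\le\int_0^T\psi(r)\Big[j\nu_0\big([r,r+\tfrac1j]\big)+{\bf 1}_{\{r\le1/j\}}\,j\nu_0\big([0,\tfrac1j]\big)\Big]dr.
\]
The second term in the bracket is bounded by a constant. The first is at most $2\tau_r^{H-1}$ if $\tau_r\ge2/j$, and at most $Cj^{1-H}\le C\tau_r^{H-1}$ otherwise. Thus $\nu_0(\Pi_j\psi)\le C\nu_0(\psi)$, which gives \eqref{mu} for $\mu^j$.

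Since $\mu^j_s(|\eta|)\le Cj\|\eta\|_1$, the first inequality in \eqref{L2} shows that $u_j$ satisfies \eqref{Lambda} with a finite constant. By Step 1 this constant is bounded independently of $j$:
\[
|u_j(t,\om+\eta)-u_j(t,\om)|\le C[\om]^{1/\alpha}\|\eta\|_1,\qquad t\ge1/j,\quad\om\in\Om^\beta,\quad\eta\in\Om.
\]
Now apply \eqref{stab}, with the original data as the second set. For $t\ge1/j$ and $\om\in\Om$,
\[
|u_j(t,\om)-u(t,\om)|\le C\sup_a\big\|\,\|\Pi_jX-X\|_\infty\big\|_{L^2}\le C\|\Pi_j\om-\om\|_\infty+Cj^{-\beta}.
\]
The right side tends to zero. This proves \eqref{main1} for $t>0$ and $\eta\in\Om$, and then in general by the continuity of $u$. Hence $\Lambda\le C$. By Proposition \ref{prop-reg}, $u\in C^{2+\alpha}_K$, and \eqref{HJB} and \eqref{main2} hold.

\medskip
\textit{Step 3. Uniqueness.} Let $\tilde u\in C^{2+\alpha}_K$ solve \eqref{HJB}, and let $\om\in\Om^\beta$. By Theorem \ref{thm-Ito}, Lemma \ref{lem-ver} applies with $t'=T$ and $y_s=\tilde u(s,\om+I^s)$. The right side of \eqref{ver} is zero. So $\tilde u=u$ on $[0,T]\times\Om^\beta$, and everywhere by continuity.
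\end{proof}

\subsection{Feynman--Kac formula and optimal controls}

Fix $t<T$ and $\om\in\Om^\beta$. For a control $a$, put
\[
\bar Y_s:=u(s,\X^s),\qquad\bar Z_s:=\sigma^\top(s,X,a_s)\,\pa_Ku(s,\X^s),\qquad\ell_s:=F-\cH(\cdot,a_s)\ge0,
\]
where $F$ and $\cH$ are evaluated at $(s,\X^s)$ and at the values of $u,\pa_Ku,\pa^2_{KK}u$ there.

\begin{cor}\label{cor-FK}
Under the assumptions of Theorem \ref{thm-main}, for every control,
\begin{equation}\label{2BSDE}
\bar Y_s=g(X)+\int_s^T\big[f(r,X,\bar Y_r,\bar Z_r,a_r)+\ell_r\big]dr-\int_s^T\bar Z_r\cdot dW_r.
\end{equation}
A control is optimal if and only if $\ell=0$, $ds\times d\mathbb P$-a.e. If $A$ is a single point, then $(\bar Y,\bar Z)$ is the solution of the BSDE in \eqref{FBSDE}.
\end{cor}

\begin{proof}
Identity \eqref{2BSDE} follows from \eqref{Ito} and \eqref{HJB}. Formula \eqref{lin} with $t'=T$ becomes $u(t,\om)-Y^{t,\om,a}_t=\E\int_t^T\cE_s\ell_sds$, with $\cE>0$. If $A$ is a single point, then $\ell=0$.
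\end{proof}

\begin{rem}
Equation \eqref{2BSDE} has the form of a second order BSDE. The general theory of Soner, Touzi, \& Zhang \cite{STZ} provides a nondecreasing process in place of $\int\ell_sds$. Here that process is absolutely continuous, and it is given explicitly by the second derivative of $u$. For $b=f=0$ and $\sigma(t,\om,a)=a$, it equals
\[
\int F(\pa^2_{KK}u)\,ds-\frac12\int\pa^2_{KK}u:d\langle M\rangle.
\]
This is the form studied for $G$-martingales by Peng, Song, \& Zhang \cite{PSZ}.
\end{rem}

\section{An application to finance}\label{sect-fin}

Consider a market with zero interest rate, a stock $S$ and a rough volatility factor $V$:
\begin{equation}\label{model}
\begin{aligned}
dS_t&=S_t\,\varsigma(V_t)\Big[\sqrt{1-\varrho_t^2}\,dW^1_t+\varrho_t\,dW^2_t\Big],\\
V_t&=V_0+\int_0^t(t-r)^{H-\frac12}\lambda_r\,\zeta(V_r)\,dW^2_r.
\end{aligned}
\end{equation}
The functions $\varsigma$ and $\zeta$ are Lipschitz, with values in a compact subset of $(0,\infty)$. The correlation $\varrho$ and the volatility of volatility $\lambda$ are not known. We assume only that $a=(\varrho,\lambda)\in\cA_0$, where $A$ is a compact subset of $(-1,1)\times(0,\infty)$. For every such $a$,
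\[
\Theta^t_T:=V_0+\int_0^t(T-r)^{H-\frac12}\lambda_r\,\zeta(V_r)\,dW^2_r=\E[V_T\,|\,\mathcal F_t]
\]
is the forward price of $V_T$. Following \cite{ER,VZ}, we suppose that this forward contract is traded.

The process $X=(\log S,V)$ is of the form \eqref{FBSDE}, with
\[
K(s,r)=\begin{pmatrix}1&0\\0&(s-r)^{H-\frac12}\end{pmatrix},\qquad b=\begin{pmatrix}-\varsigma^2/2\\0\end{pmatrix},\qquad\sigma=\begin{pmatrix}\varsigma\sqrt{1-\varrho^2}&\varsigma\varrho\\0&\lambda\zeta\end{pmatrix}.
\]
Take $f=0$, and let the claim $g(X)$ be Lipschitz for the norm $\|\cdot\|_1$. This includes European puts, discretely monitored Asian and lookback puts with a fixed strike, and options on the realized variance $\int_0^T\varsigma^2(V_t)dt$. Assumptions \ref{assum-K} and \ref{assum-data} hold. Let $u$ be the solution of \eqref{HJB}, and let $\om^0$ be the constant path $(\log S_0,V_0)$.

\begin{cor}\label{cor-hedge}
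Let $(p^1_t,p^2_t):=\pa_Ku(t,\X^t)$. For every $a\in\cA_0$, almost surely,
\begin{equation}\label{hedge}
u(0,\om^0)+\int_0^T\frac{p^1_t}{S_t}\,dS_t+\int_0^T(T-t)^{\frac12-H}p^2_t\,d\Theta^t_T=g(X)+\int_0^T\ell_t\,dt\ \ge\ g(X).
\end{equation}
No smaller initial capital superhedges $g(X)$ for all $a$ by strategies whose gains are supermartingales. If $A$ is a single point, the strategy replicates $g(X)$.
\end{cor}

\begin{proof}
The two components of $\sigma\,dW_t$ are $dS_t/S_t$ and $(T-t)^{1/2-H}d\Theta^t_T$. So \eqref{hedge} is \eqref{2BSDE}. If an initial capital $z$ superhedges for all $a$ with supermartingale gains, then taking expectations gives $z\ge\sup_a\E g(X)=u(0,\om^0)$. If $A$ is a single point, then $\ell=0$.
\end{proof}

The strategy is one fixed function of the state $\X^t$, the same for all values of the unknown parameters. Two instruments suffice, even for path dependent claims. When $m=1$, \eqref{main2} shows that the number of forward contracts held is bounded by a constant.

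\begin{rem}
Taking $\varsigma=\zeta$ to be the square root with a floor and a cap gives a model of rough Heston type. Taking $\zeta=1$ and $\varsigma$ a truncated exponential gives one of rough Bergomi type. Our theorem does not cover the untruncated models, whose coefficients are neither bounded nor uniformly elliptic. For the rough Heston model the degeneracy is serious. Its variance has an atom at zero (Bourdon \& Jeannin \cite{BJ}, Friesen, Gerhold, \& Wiedermann \cite{FGW}), and pathwise uniqueness fails (Huber \cite{Huber}, Neuman \cite{Neuman}).
\end{rem}

\section{Appendix}

\noindent\textbf{Wellposedness of \eqref{FBSDE}.} By Lemma \ref{lem-I} (i), the right side of the forward equation maps a continuous adapted process $X$ to a continuous adapted process $\mathcal TX$. By Assumption \ref{assum-data} (ii),
\[
\E|\mathcal TX_s-\mathcal TX'_s|^2\le C\int_t^s(s-r)^{2H-1}\sup_{r'\le r}\E|X_{r'}-X'_{r'}|^2dr.
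\]
So $\mathcal T$ is a contraction for the norm $\sup_se^{-\lambda s}\|X_s\|_{L^2}$ when $\lambda$ is large. The Picard iterates converge, and so do their bounded drift and diffusion coefficients. The limit is therefore continuous, by Lemma \ref{lem-I} (i), and it is the unique solution. The backward equation is a Lipschitz BSDE with square integrable data in a Brownian filtration. It has a unique solution \cite[Chapter 4]{Zhang}, and $Y_t$ is deterministic.

\begin{proof}[Proof of \eqref{DPP}]
This is the argument of Peng \cite{Peng}, combined with the flow property of \cite{VZ}. Let $a\in\cA_t$; we may take a version that is progressively measurable for the raw filtration. Freezing the trajectory $\mathsf w$ of $W-W_t$ on $[t,t']$ turns $a$ into a control $a^{\mathsf w}\in\cA_{t'}$. We have $X=\X^{t'}+\int_{t'}^TK^rdM_r$, and the increments of $W$ after $t'$ are independent of $\mathsf w$. Uniqueness for \eqref{FBSDE} therefore gives, for almost every $\mathsf w$,
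\[
Y^{t,\om,a}_{t'}(\mathsf w)=Y_{t'}^{t',\X^{t'}(\mathsf w),a^{\mathsf w}}\le u\big(t',\X^{t'}(\mathsf w)\big).
\]
By the comparison theorem for BSDEs, $Y^{t,\om,a}_t\le\hat Y^a_t$.

Conversely, partition $\Om$ into countably many Borel sets $O_i$ of diameter at most $\eps$. Pick $\om^i\in O_i$ and an $\eps$-optimal control $a^i\in\cA_{t'}$ for $(t',\om^i)$. Let $\bar a$ equal $a$ before $t'$, and equal $a^i$ after $t'$ on the event $\{\X^{t'}\in O_i\}$. The identity above and \eqref{L2} give $Y^{t,\om,\bar a}_{t'}\ge u(t',\X^{t'})-C\eps$. By comparison and stability, $u(t,\om)\ge Y^{t,\om,\bar a}_t\ge\hat Y^a_t-C\eps$.
\end{proof}

We use the Evans--Krylov theorem in the following form; see \cite{Krylov82,Krylov87,Wang}. We write $B_\rho$ for the open ball of radius $\rho$ about the origin in $\R^d$.

\begin{thm}\label{thm-EK}
There are $\bar\alpha\in(0,1)$ and $C$, depending only on $d$ and $c_0$, such that the following hold for the equation $\pa_sv+G(\pa^2_{xx}v)=0$, whenever $G\in\mathcal G$.

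(i) For all continuous data on $(\{1\}\times\overline B_\rho)\cup([0,1]\times\pa B_\rho)$, there is a solution with these data in $C([0,1]\times\overline B_\rho)\cap C^{1,2}([0,1)\times B_\rho)$.

(ii) Every bounded classical solution on $[0,1)\times B_2$ satisfies
\[
\|v\|_{C^{1+\bar\alpha/2,\,2+\bar\alpha}([0,1/2]\times\overline B_1)}\le C\sup|v|.
\]
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem-Cauchy}]
Let $v_j$ be the solution on $[0,1]\times\overline B_j$ with boundary data $\psi(x)$. We have $|G(\gamma)|\le C|\gamma|$. So, for large $C$, the function $8e^{C(1-s)}(1+|x|^2)^{3/2}$ is a supersolution and its negative is a subsolution. The maximum principle gives
\begin{equation}\label{bar1}
|v_j(s,x)|\le C(1+|x|)^3.
\end{equation}
Next, for $x_0\in\R^d$ and $0<\rho\le1$,
\[
|\psi(x)-\psi(x_0)|\le R(1+|x_0|)\Big(\rho+\frac{2|x-x_0|^2}\rho\Big).
\]
Replacing $|x-x_0|^2$ by $|x-x_0|^2+C(1-s)$ turns the right side into a supersolution, and its negative into a subsolution. Hence
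\begin{equation}\label{bar2}
|v_j(s,x)-\psi(x_0)|\le CR(1+|x_0|)\rho\qquad\text{for }1-\rho^2\le s\le1,\quad|x-x_0|\le2\rho.
\end{equation}
The class $\mathcal G$ is invariant under parabolic scaling. By \eqref{bar1} and Theorem \ref{thm-EK} (ii), a subsequence of $v_j$ converges locally in $C^{1,2}$ to a solution $v$ on $[0,1)\times\R^d$. It inherits \eqref{bar1} and \eqref{bar2}, and so it attains the value $\psi$ continuously at $s=1$.

Apply the scaled form of Theorem \ref{thm-EK} (ii) to $v-\psi(x_0)$ on the cylinder in \eqref{bar2}. At the point $(1-\rho^2,x_0)$ we obtain
\[
\rho^2|\pa_sv|+\rho|\pa_xv|+\rho^2|\pa^2_{xx}v|\le C(1+|x_0|)^3\min(1,R\rho).
\]
This is the stated bound on the derivatives. The Taylor estimate follows from \eqref{bar1} and Theorem \ref{thm-EK} (ii) at the origin.
\end{proof}

\end{document}
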